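\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{result}[theorem]{Result}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OM}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\levi}{\mathfrak{L}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\er}{\operatorname{Re}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mean}{\operatorname{mean}}

\begin{document}

\title[Majorants and zero sets]{Plurisubharmonic majorants and zero sets on pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

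\begin{abstract}
On a strictly pseudoconvex domain, the Blaschke condition characterises the zero sets of the
Nevanlinna class. We prove that this theorem of Henkin and Skoda holds, with an arbitrarily small
loss in the exponent, on {\em every} smoothly bounded pseudoconvex domain in $\C^n$. We also show
that the loss cannot be removed, even for a domain in $\C^3$ with real-analytic boundary. In place
of bumping, the proof uses the K\"ahler--Einstein metric to dominate any plurisubharmonic
function by a logarithmically plurisubharmonic function of almost the same growth.
\end{abstract}

\maketitle

\section{Introduction}

Function theory on a weakly pseudoconvex domain rests largely on estimates for the
$\dbar$-problem, and these have usually been sought through a fine description of the boundary.
Bharali and Stens{\o}nes \cite{BS} took up one part of this programme: the bumping of finite-type
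domains in $\C^3$ at points that are not semiregular. Sup-norm estimates on all pseudoconvex domains in
$\C^3$ with real-analytic boundary were later asserted along these lines in \cite{GSS}, but Du \cite{Du} has shown
that they are false. One must therefore ask how much survives of each classical application of
$\dbar$-estimates. We treat the description of zero sets.

Let $\OM\subset\C^n$ be a bounded domain with $C^\infty$ boundary, and let $\delta$ be comparable to
the distance from $\bdy\OM$. The Nevanlinna class $N_0(\OM)$ consists of the $f\in\hol(\OM)$ for
which the integrals of $\log^+|f|$ over the level sets of a defining function remain bounded near $\bdy\OM$. For $a>0$, the
class $N_a(\OM)$ is defined by $\int_\OM\delta^{a-1}\log^+|f|\,dV<\infty$. By Green's formula, the
divisor $X$ of a function $f\not\equiv0$ in $N_a(\OM)$ satisfies the Blaschke condition
\begin{equation}\tag{$B_a$}
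\int_X\delta^{1+a}\,d\sigma_X<\infty,
\end{equation}
where $\sigma_X$ is the area measure, counted with multiplicity. The problem is the converse:
\begin{itemize}
\item[(*)] Let $\OM$ be pseudoconvex, and let $X$ satisfy $(B_a)$ and be the divisor of some
holomorphic function. Is $X$ the divisor of a function in $N_a(\OM)$?
\end{itemize}
The second hypothesis is topological, and is automatic if $H^2(\OM,\mathbb Z)=0$.

For strictly pseudoconvex domains the answer is affirmative, by Henkin \cite{He} and Skoda \cite{Sk}
when $a=0$, and by Dautov and Henkin \cite{DH} when $a>0$. The case $a=0$ has been extended to complex
ellipsoids \cite{BoC}, to finite-type domains in $\C^2$ \cite{CNS}, to convex domains of finite type
\cite{BCD,Cu,DM}, and to lineally convex domains of finite type \cite{CDM}. These proofs use kernels
adapted to the boundary geometry. We know of no earlier answer to (*) for general finite-type
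domains in $\C^3$, and of no result with the correct exponent for general pseudoconvex domains.

We shall see that (*) is always true up to an arbitrarily small change of $a$, and false as it
stands. It fails on the following domains.
\smallskip

\noindent{\em Example 1:} For $n\geq3$,
\[
\OM_1=\Big\{(z,w)\in\C^{n-1}\times\C:\ |w|^2+|z_1|^4|z_2|^2+|z_1|^8+|z_2|^8+\sum_{3\leq j<n}|z_j|^2<1\Big\}.
\]

\noindent{\em Example 2:} A smoothly bounded pseudoconvex complete Reinhardt domain
$\OM_2\subset\C^2$ of infinite type, described in Section~\ref{S:main}.
\smallskip

When $n=3$, the lowest-order tangential term of $\OM_1$ at $(0,1)$ is $|z_1^2z_2|^2$, which is harmonic along two
complex lines. This is the kind of polynomial studied in \cite{BS}, and it is what causes the failure.

\section{Statement of results}\label{S:results}

From now on $\OM\subset\C^n$ is bounded and pseudoconvex, with $C^\infty$ boundary. For a function $f$
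and a vector $Y\in\C^n$, write $\levi f=\sum f_{j\bar k}Y_j\overline{Y_k}$ and $f'=\sum f_jY_j$.
A defining function $\rho$ satisfies $\levi\rho\geq-C|Y|(|\rho'|+|\rho||Y|)$ on $\OM$. Put
$\delta=-\rho$ and $\ell=-\log\delta$. It follows that
\begin{equation}\label{E:oka}
\levi\ell\geq r|\ell'|^2-C_r|Y|^2\qquad\text{for every }r<1.
\end{equation}
As in \cite{DF}, replace $\rho$ by $c\rho e^{-T|z|^2}$, with $T$ large and $c$ small. We may then also assume
that $\ell\geq1$, that $100\,\delta\leq\operatorname{dist}(\cdot,\bdy\OM)$, and that
\begin{equation}\label{E:df}
\levi\ell\geq|Y|^2+\eta|\ell'|^2\qquad\text{for some }\eta>0.
\end{equation}
In particular $-\delta^\eta$ is plurisubharmonic (psh). We call $s\geq0$ {\em log-psh} if $\log s$ is
psh; this property is preserved by sums and products. Let $Q(z)$ be the Euclidean ball with centre $z$ and radius
$3\delta(z)^{n+1}$, and let $Mu(z)$ be the mean of $|u|$ over $Q(z)$.

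H\"ormander's theorem allows the weight $1/s$ when $s$ is log-psh, but in general not when $s$ is merely psh.
Our first result, which may be of independent interest, bridges this gap.

\begin{theorem}\label{T:maj}
Let $a,\eps>0$, and let $V'\Subset V$ be open subsets of $\C^n$. Let $u$ be psh on $\OM\cap V$, with
$\int_{\OM\cap V}|u|\delta^{a-1}dV<\infty$. Then there is a smooth log-psh function $s\geq1$ on $\OM$ such that
\[
\int_\OM s\,\delta^{a+\eps-1}dV<\infty,
\]
and $s\geq Mu$ at all points of $\OM\cap V'$ sufficiently close to $\bdy\OM$.
\end{theorem}

Call $\OM$ {\em strictly star-shaped} if it is star-shaped about $0\in\OM$ and the radial vector field is
transverse to $\bdy\OM$. Both of our examples are of this kind.

\begin{theorem}\label{T:pot}
Let $u\not\equiv-\infty$ be psh on $\OM$.

\noindent 1) If $b\geq0$ and $\int_\OM\delta^{1+b}\Delta u<\infty$, then for each $a>b$ there is an
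$H\in\hol(\OM)$ with $\int_\OM|u-\er H|\,\delta^{a-1}dV<\infty$.

\noindent 2) If $\OM$ is strictly star-shaped and $\int_\OM\delta^{1-\eps}\Delta u<\infty$ for some
$\eps>0$, then there is an $H\in\hol(\OM)$ with
$\sup_{\varrho<1}\int_{\bdy\OM}(u-\er H)^+(\varrho\zeta)\,d\sigma(\zeta)<\infty$.
\end{theorem}

The proof of Theorem~\ref{T:pot} has the following outline.
\begin{itemize}
\item {\em Step 1:} Regularise $u$, and subtract a pluriharmonic function so that $u$ has some
polynomial growth.
\item {\em Step 2:} Take $s$ from Theorem~\ref{T:maj}. A bounded function of $u/s$ gives a weight whose
curvature contains $\ddb u$ itself. With it we approximate each $\bdy u/\bdy z_j$ by a holomorphic function.
\item {\em Step 3:} Integrate locally, and patch using Theorem~\ref{T:maj} again. This essentially halves the
excess in the growth exponent, and we repeat.
\end{itemize}
We can now state our answer to (*).

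\begin{maintheorem}\label{MT:pos}
Let $\OM\subset\C^n$ be any bounded pseudoconvex domain with $C^\infty$ boundary, and let $X$ be the
divisor of a holomorphic function on $\OM$.

\noindent 1) If $X$ satisfies $(B_b)$, $b\geq0$, then for every $a>b$ it is the divisor of a function in $N_a(\OM)$.

\noindent 2) If $\OM$ is strictly star-shaped and $\int_X\delta^{1-\eps}d\sigma_X<\infty$ for some
$\eps>0$, then $X$ is the divisor of a function in $N_0(\OM)$.
\end{maintheorem}

Thus the infimum of the $a>0$ for which $X$ is the divisor of a function in $N_a$ equals the infimum of the
$a>0$ for which $(B_a)$ holds.

\begin{maintheorem}\label{MT:neg}
Let $\OM$ be $\OM_1$ or $\OM_2$, and let $a\geq0$. There are $f_+,f_-\in\hol(\OM)$, not identically zero, such that
$f_+f_-\in N_a(\OM)$, while the divisor of $f_+$ is not the divisor of any function in $N_a(\OM)$.
\end{maintheorem}

The divisor of $f_+$ satisfies $(B_a)$, so (*) fails. Moreover, on these domains
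{\em no} condition inherited by subdivisors can characterise the zero sets of $N_a$. Example~2
shows that finite type cannot simply be dropped from \cite{CNS}.

Two questions remain open here. We do not know whether a power of $\log(1/\delta)$ can replace our
loss of $\delta^{-\eps}$, nor whether Part~(2) of Main Theorem~\ref{MT:pos} holds without star-shapedness.

\section{Some technical propositions}\label{S:tech}

We write $A\lesssim A'$ for $A\leq CA'$, and let $\beta$ be the Euclidean K\"ahler form.

\begin{result}[\cite{CY80,MY}]
There is a smooth function $\psi$ on $\OM$ such that $\omega=\ddb\psi$ is a complete K\"ahler metric
and $\omega^n=e^\psi dV$. In particular, $\operatorname{Ric}\omega=-\omega$.
\end{result}

Below, $B=B(y,R)$ is a geodesic ball for $\omega$, $kB=B(y,kR)$, and $\vol$ and $\mean$ refer to
$\omega^n$. We write $|B|$ for the Lebesgue measure of $B$. Psh functions are subharmonic for $\omega$.
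We use four standard consequences of a lower Ricci bound. For radii at most $4$, their constants depend only on $n$.
\begin{itemize}
\item[(R1)] $\vol(2B)\lesssim\vol(B)\lesssim1$ (Bishop--Gromov).
\item[(R2)] If $F>0$ is harmonic on a unit ball, then $|\nabla F|\lesssim F$ at its centre
\cite{CY75}. We use this on $\OM\times\mathbb R$.
\item[(R3)] If $u$ is subharmonic on $2B$, then $\sup_Bu^+\lesssim\mean_{2B}u^+$ \cite{LS}.
\item[(R4)] If $v>0$ is superharmonic on $\OM$, then $\mean_{B(y,2)}v\lesssim v(y)$. This follows from
the lower bound for the heat kernel in \cite{LY}.
\end{itemize}

\begin{lemma}\label{L:ke}
We have $\beta\lesssim\omega\lesssim\delta^{-2n}\beta$, $\ |\psi|\lesssim\ell$, and
$|\nabla\psi|_\omega\lesssim\ell$. Hence the Euclidean ball $3Q(z)$ has $\omega$-diameter
$O(\delta(z))$, and $\psi$ has bounded oscillation on it.
\end{lemma}
\begin{proof}
Yau's Schwarz lemma \cite{Ya}, applied to the inclusion of $\OM$ in a large ball, gives $\beta\lesssim\omega$.
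So $\psi$ is bounded below. Comparison with the K\"ahler--Einstein potential of an inscribed ball,
by the maximum principle, gives $e^\psi\lesssim\delta^{-2n}$. This bounds $\psi$ and the largest eigenvalue of
$\omega$. Finally, $\Delta_\omega\psi$ is constant. For suitable $c$ and $C$, the function $\psi+C-ct^2$ is therefore
harmonic on $\OM\times\mathbb R$ and positive for $|t|\leq1$. Apply (R2).
\end{proof}

The next lemma is an inequality of Chern--Levine--Nirenberg type that uses only Lipschitz cut-off functions.
That Monge--Amp\`ere estimates can replace local control of a K\"ahler metric is an idea
familiar from \cite{GPSS}.

\begin{lemma}\label{L:cln}
Let $B=B(y,R)$, $R\leq1$. On $4B$, let $v\geq0$ be plurisuperharmonic and let $\varphi$ be psh, with
$-1\leq\varphi\leq0$. Suppose that $\varphi$ is smooth or that $v\equiv1$. Then
\[
\int_{\overline{2B}}v^{1/2}(\ddb\varphi)^n\leq C_R\int_{3B}v^{1/2}\omega^n.
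\]
\end{lemma}
\begin{proof}
We prove this with $\frac52B$ on the left. By regularisation we may assume that $v>0$ and $\varphi$ are smooth.
Let $T=(\ddb\varphi)^k\wedge\omega^{n-1-k}$, and write $\|\bdy f\|^2=i\bdy f\wedge\dbar f\wedge T$.
Let $f$ be real, Lipschitz and compactly supported. Integrating $f^2\ddb(1+\varphi)^2\wedge T$ by parts and
using the Cauchy--Schwarz inequality, we get $\int f^2\|\bdy\varphi\|^2\leq4\int\|\bdy f\|^2$. A second
integration by parts gives
\[
\int f^2\,\ddb\varphi\wedge T\leq4\int\|\bdy f\|^2.
\]
For a Lipschitz cut-off function $\chi$, integrating $\chi^2v^{-1/2}\ddb v\wedge T\leq0$ by parts gives
$\int\chi^2v^{-3/2}\|\bdy v\|^2\leq16\int v^{1/2}\|\bdy\chi\|^2$. With $f=\chi v^{1/4}$ we obtain
\[
\int\chi^2v^{1/2}\,\ddb\varphi\wedge T\lesssim\int v^{1/2}\|\bdy\chi\|^2.
\]
If $\chi$ is a function of the distance from $y$, then $i\bdy\chi\wedge\dbar\chi\leq C_R\,\omega$. Use this
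for $k=n-1,\dots,0$, with nested balls between $\frac52B$ and $3B$.
\end{proof}

\begin{lemma}\label{L:harn}
1) With $B$ and $v$ as above, if $z\in B$ and $\delta(z)$ is small (depending on $R$), then
\[
Mv(z)\leq C_R\,\ell(z)^{2n}\mean_{3B}v.
\]
2) If $z,z'$ are at $\omega$-distance at most $1$, then $\delta(z)\lesssim\ell(z)^C\delta(z')$ and
$\ell(z')\lesssim\ell(z)$.
\end{lemma}
\begin{proof}
Let $\varrho$ be the radius of $Q(z)$. By Lemma~\ref{L:ke}, $3Q(z)\subset2B$. The function
$\varphi=\log(|\cdot-z|^2+\varrho^2)$ has oscillation $O(\ell(z))$ on $\OM$, and
$(\ddb\varphi)^n\gtrsim\varrho^{-2n}dV$ on $Q(z)$. By Lemma~\ref{L:cln},
\[
\inf_{Q(z)}v^{1/2}\leq C_R\,\ell(z)^n\int_{3B}v^{1/2}\omega^n.
\]
Euclidean superharmonicity on $3Q(z)$ gives $Mv(z)\leq4^n\inf_{Q(z)}v$. Part~(1) now follows from the
Cauchy--Schwarz inequality and (R1).

For Part~(2) we may assume, by completeness, that $z$ is close to $\bdy\OM$. Apply Part~(1) to $v=\delta^\eta$ and
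$B=B(z,1/4)$, and then (R1) and (R4) at $z'$. This gives
$\delta(z)^\eta\lesssim\ell(z)^{2n}\delta(z')^\eta$, which implies both claims.
\end{proof}

We also need three facts from $L^2$ theory. The first comes from the method of Berndtsson and Charpentier
\cite{BeC}.

\begin{lemma}\label{L:l2}
Let $r<1$, let $\Phi$ be psh on $\OM$, and let $f$ be a $\dbar$-closed $(0,1)$-form. Let $|f|_*$ be its norm
for the metric $\beta+i\bdy\ell\wedge\dbar\ell$. If the right-hand side below is finite, then
$\dbar x=f$ has a solution with
\[
\int_\OM|x|^2e^{-\Phi}\delta^{-r}dV\leq C_r\int_\OM|f|_*^2\,e^{-\Phi}\delta^{-r}dV.
\]
\end{lemma}
\begin{proof}
Adding a multiple of $\ell$ to $\Phi$, we may assume that $r>0$. By approximation we may work on a relatively compact
pseudoconvex subdomain, with $\Phi$ smooth. Fix $r'\in(r,1)$. By \eqref{E:oka}, for $T$ large,
$\Phi_1=\Phi+T|z|^2$ satisfies $\levi(\Phi_1+r\ell)\geq|Y|^2+rr'|\ell'|^2$. Let $x$ be the minimal
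solution in $L^2(e^{-\Phi_1})$. Then $xe^{r\ell}$ is orthogonal to the holomorphic functions in
$L^2(e^{-\Phi_1-r\ell})$, and H\"ormander's estimate gives
\[
\int|x|^2e^{r\ell-\Phi_1}\leq\int|f+rx\,\dbar\ell|^2_{\ddb(\Phi_1+r\ell)}\,e^{r\ell-\Phi_1}.
\]
The squared norm of $r\dbar\ell$ is at most $r/r'<1$, so the term in $x$ can be absorbed.
\end{proof}

\begin{result}[Demailly \cite{De}]\label{R:dem}
Let $P$ be log-psh on $\OM$, let $m\in\mathbb Z_+$, and let $(e_j)$ be an orthonormal basis of the holomorphic functions in
$L^2(\OM,P^{-m}dV)$. If $\varrho<\operatorname{dist}(z,\bdy\OM)$, then
\[
P(z)\lesssim\Big(\sum_j|e_j(z)|^2\Big)^{1/m}\lesssim\varrho^{-2n/m}\sup_{|\zeta-z|<\varrho}P(\zeta),
\]
with constants depending only on $\OM$.
\end{result}

If $P$ is bounded below by a positive constant on a compact set, then by Dini's theorem finitely many $e_j$ already give the corresponding lower bound
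on that set.

The third fact is the vector-valued form of an extension theorem of Berndtsson and P\u{a}un \cite{BP}. We recall
their argument.

\begin{lemma}\label{L:bp}
Let $W\subset\OM\times\D$ be a pseudoconvex open set, and $D=\{z:(z,0)\in W\}$. Let
$e:\OM\to\C^N$ be holomorphic, with $A=\int_D|e|^{2/m}dV<\infty$. There is a holomorphic map $E:W\to\C^N$ with
$E(\cdot,0)=e$ on $D$ and $\int_W|E|^{2/m}dV\lesssim A$. The constant is absolute.
\end{lemma}
\begin{proof}
By a normal families argument, it suffices to work on a pseudoconvex $W'\Subset W$. Components
that miss $D\times\{0\}$ can be ignored. Put $E_0(z,\tau)=e(z)$. Given $E_k$, extend each component of $e$ by the
Ohsawa--Takegoshi theorem \cite{OT}, with the weight $|E_k|^{-2+2/m}$. This gives an extension $E_{k+1}$ with
$\int|E_{k+1}|^2|E_k|^{-2+2/m}\leq C_0A$. By H\"older's inequality,
\[
\int|E_{k+1}|^{2/m}\leq(C_0A)^{1/m}\Big(\int|E_k|^{2/m}\Big)^{1-1/m}.
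\]
Hence $\limsup_k\int|E_k|^{2/m}\leq C_0A$.
\end{proof}

\section{The proof of Theorem~\ref{T:maj}}\label{S:maj}

Fix a small $R>0$, and let $m=\lceil1/R\rceil$. Let $B=B(y,R)$, $\delta_0=\delta(y)$ and $\Lambda=\ell(y)$. We assume
throughout that $\delta_0$ is small, depending on $R$. We write
\[
A\preceq A'\quad\text{if}\quad A\leq C_R\,\delta_0^{-CR}A',
\]
where {\em $C$ is independent of $R$}, and neither constant depends on $y$. For instance, $\Lambda^C\preceq1$.
By Lemmas~\ref{L:ke} and~\ref{L:harn}, on $8B$ we have
\begin{equation}\label{E:const}
\delta\preceq\delta_0\preceq\delta,\qquad e^\psi\preceq e^{\psi(y)}\preceq e^\psi.
\end{equation}
Let $u$ be psh on $8B$, and $S=\sup_{4B}u^+$. Apply (R3) to $u$, and Lemma~\ref{L:harn} to $v=S-u$. With
\eqref{E:const}, this gives
\begin{equation}\label{E:mean}
\sup_BMu\preceq\frac1{|B|}\int_{8B}|u|\,dV.
\end{equation}

The main point is the existence of peak functions with almost the least possible mass. In Step~2 below, the device of
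varying a domain through the sublevel sets of an extremal function is borrowed from \cite{BL}.

\begin{proposition}\label{P:peak}
For each $r<1$ there is a continuous log-psh function $P$ on $\OM$ such that $P\geq1$ on $B$ and
\[
\int_\OM P\,\delta^{-r}dV\preceq\delta_0^{-r}|B|.
\]
\end{proposition}
\begin{proof}
{\bf Step 1.} {\em A sublevel set of small volume.}

Let $\varphi$ be the relative extremal function of the open set $2B$ in $\OM$. It is psh, $-1\leq\varphi<0$, it equals $-1$ on
$2B$, and $(\ddb\varphi)^n$ is supported in $\overline{2B}$ \cite{BT}. By Lemma~\ref{L:cln},
\[
\int_\OM(\ddb\varphi)^n\leq C_R\vol(B).
\]
By extremality, $\varphi\geq-(\delta/\inf_{2B}\delta)^\eta$. So $\varphi$ tends to $0$ at $\bdy\OM$, and by
Lemma~\ref{L:harn} the set $D_0=\{\varphi<-R/4\}$ lies in $\{\delta>\delta_0^2\}$.

Choose $C'$ such that $|\psi|\leq C'\Lambda$ on $\{\delta\geq\delta_0^3\}$. On that set put
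\[
\widetilde\psi=\max\big(\psi-2C'\Lambda,\ -4C'\Lambda(\delta/\delta_0^2)^\eta\big).
\]
The second entry is the larger one near $\{\delta=\delta_0^3\}$, and we use it to extend $\widetilde\psi$ to $\OM$. Then
$\widetilde\psi$ is psh, $-3C'\Lambda\leq\widetilde\psi\leq0$, and $\ddb\widetilde\psi=\omega$ on $D_0$. Apply the
comparison principle \cite{BT} to $\varphi$ and $\frac R8\big(\widetilde\psi/(3C'\Lambda)-1\big)$. We get
\begin{equation}\label{E:volD}
\int_{D_0}e^\psi dV=\vol(D_0)\leq C_R\Lambda^n\vol(B).
\end{equation}

Now apply Result~\ref{R:dem} to $e^{\psi-\psi(y)}$, with $\varrho=\delta(z)^{n+1}$, keeping finitely many basis
elements. By \eqref{E:const} and \eqref{E:volD}, we obtain a holomorphic map $e:\OM\to\C^N$ with
\begin{equation}\label{E:e}
1\preceq|e|^{2/m}\ \text{ on }B,\qquad\int_{D_0}|e|^{2/m}dV\preceq|B|.
\end{equation}

\noindent{\bf Step 2.} {\em The case $r\leq0$.}

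Let $\kappa$ be the bounded harmonic function on $\D$ whose boundary values are $1/2$ on an arc of relative length $R$,
and $-R/4$ elsewhere. Then $\kappa<1/2$ and $\kappa(0)\geq R/4$. Choose an annulus $\mathcal A\Subset\D$ centred at $0$,
with normalised area measure $\nu$, such that $G=\mathcal A\cap\{\kappa<0\}$ has $\nu(G)\geq1-2R$. The set
\[
W=\{(z,\tau)\in\OM\times\D:\varphi(z)+\kappa(\tau)<0\}
\]
is pseudoconvex. It contains $2B\times\D$ and $\OM\times\overline G$, and its slice at $\tau=0$ lies in $D_0$.
Lemma~\ref{L:bp} extends $e$ from this slice to a map $E$ with $\int_W|E|^{2/m}\preceq|B|$. Put
\[
P_0(z)=\frac1{\nu(G)}\int_G|E(z,\tau)|^{2/m}d\nu(\tau).
\]
This function is continuous and log-psh on $\OM$, and $\int_\OM P_0\,dV\preceq|B|$.

Fix $z\in B$, and let $F(\tau)=\log|E(z,\tau)|^{2/m}$, which is subharmonic on $\D$. By \eqref{E:e},
$F(0)\geq-CR\Lambda-C_R$. The sub-mean-value inequality, on the product of $Q(z)$ with a small disc, gives
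$F\leq C\Lambda+C_R$ on $\mathcal A$. Therefore
\[
\int_GF\,d\nu\geq F(0)-2R(C\Lambda+C_R)\geq-CR\Lambda-C_R.
\]
By Jensen's inequality, $1\preceq P_0$ on $B$. Multiplying $P_0$ by a constant that is $\preceq1$, we may assume that $P_0\geq1$ on $B$.
This proves the case $r=0$. For $r<0$, use a multiple of the log-psh function $P_0\,(\delta/\delta_0)^r$.
\smallskip

\noindent{\bf Step 3.} {\em The case $0<r<1$.}

Apply Result~\ref{R:dem} to $P_0$, with $\varrho=\delta(z)$. The sub-mean-value inequality gives
$\int\sup_{|\zeta-z|<\delta(z)}P_0(\zeta)\,dV(z)\lesssim\int P_0\,dV$. We thus get a holomorphic map $h_0$ on $\OM$, with values in some
$\C^N$, such that $|h_0|\geq1$ on $B$ and
\[
A_0:=\int_\OM|h_0|^{2/m}\delta^{-r_0}dV\preceq|B|,\qquad r_0=-2n/m.
\]
Fix $r_*\in(r,1)$, and put $r_{j+1}=r_j+(r_*-r_j)/m$. Let $J$ be the first index with $r_J\geq r$. It is independent of $y$,
and $r_J-r\leq C/m$. We construct $h_1,\dots,h_J$ inductively, and write
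$A_j=\int|h_j|^{2/m}\delta^{-r_j}dV$.

Let $\delta_1=\delta_0^{1+R}$. Let $\chi$ be a cut-off function of $\delta/\delta_1$ that equals $0$ for $\delta\leq\delta_1$ and $1$
for $\delta\geq2\delta_1$. Then $|\dbar\chi|_*\lesssim1$. The psh function $w=-(\delta/\delta_1)^\eta$ is bounded on the
support of $\dbar\chi$. By Lemma~\ref{L:harn}, on $2B$ we have $\chi=1$ and $w\leq-\delta_0^{-R\eta/2}$. Use
Lemma~\ref{L:l2}, componentwise, to solve $\dbar x=h_j\dbar\chi$ with
\begin{equation}\label{E:shift}
\int_\OM|x|^2|h_j|^{-2+2/m}e^{-w}\delta^{-r_*}dV\lesssim\delta_1^{r_j-r_*}A_j.
\end{equation}
The map $h_{j+1}=\chi h_j-x$ is holomorphic. Since $e^{-w}\geq1$, the integral
$\int|h_{j+1}|^2|h_j|^{-2+2/m}\delta^{-r_*}$ obeys the same bound. H\"older's inequality now gives
\[
A_{j+1}\lesssim\big(\delta_1^{r_j-r_*}A_j\big)^{1/m}A_j^{1-1/m}=\delta_1^{r_j-r_{j+1}}A_j.
\]
In particular, the $A_j$, and hence the $|h_j|$ on $2B$, are bounded by $\delta_0^{-C_R}$. On $2B$ the map $x$ is
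holomorphic and $e^{-w}\geq\exp(\delta_0^{-R\eta/2})$. So \eqref{E:shift} and the sub-mean-value inequality give
$|x|\leq1/(2J)$ on $B$, for $\delta_0$ small.

Thus $|h_J|\geq1/2$ on $B$, and $A_J\leq C_R\delta_1^{r_0-r_J}A_0\preceq\delta_0^{-r}|B|$. Take $P=|2h_J|^{2/m}$.
\end{proof}

\begin{proof}[{\bf The proof of Theorem~\ref{T:maj}}]
Let $\{y_i\}$ be a maximal $R$-separated set for $\omega$. The balls $B_i=B(y_i,R)$ cover $\OM$, and by (R1) the
balls $8B_i$ have bounded overlap. Retain only those $B_i$ that meet $V'$ and for which $\delta(y_i)$ is small. Since
$\beta\lesssim\omega$, for small $R$ these satisfy $8B_i\subset V$.

Let $m_i=\sup_{B_i}Mu$, and let $P_i$ be given by Proposition~\ref{P:peak} with $r=1-a-\eps$. By \eqref{E:const} and
\eqref{E:mean},
\[
m_i\int_\OM P_i\,\delta^{a+\eps-1}dV\leq C_R\,\delta(y_i)^{\eps-CR}\int_{8B_i}|u|\,\delta^{a-1}dV.
\]
Choose $R$ so that $CR<\eps$. Then $s_0=1+\sum m_iP_i$ is integrable against $\delta^{a+\eps-1}$. By the sub-mean-value
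inequality the series converges locally uniformly, so $s_0$ is continuous and log-psh. It dominates $Mu$ where required.
Finally, Richberg's theorem \cite{Ri} gives a smooth psh function lying between $\log s_0+|z|^2$ and
$\log s_0+|z|^2+1$. Let $s$ be its exponential.
\end{proof}

\section{The proof of Theorem~\ref{T:pot}}\label{S:pot}

Let $\chi\geq0$ be a smooth radial function of integral $1$, supported in the unit ball. Put
\[
U(z,t)=\int u(z+e^t\zeta)\chi(\zeta)\,dV(\zeta).
\]
Then $U(z,\er\tau)$ is smooth and psh in $(z,\tau)$, and $U$ is convex and increasing in $t$. From now on, $U$ and its derivatives are
evaluated at $t(z)=-(n+1)\ell(z)$. Define
\[
u_*(z)=U(z,t(z)),\qquad g_j(z)=\frac{\bdy U}{\bdy z_j}(z,t(z)).
\]
Let $\mu(z)$ be the mean of the measure $\Delta u$ over $Q(z)$. The derivative $U_t$ is $e^{2t}$ times the convolution, at scale $e^t$,
of $\Delta u$ with the smooth function $\int_{|\zeta|}^\infty x\chi(x)\,dx$. Hence
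$U_{j\bar j}\lesssim\mu$ and $U_t+|U_{tt}|\lesssim\delta^2\mu$. By Fubini's theorem, for each real $c$,
\begin{equation}\label{E:fub}
\int\delta^c\mu\,dV\lesssim\int\delta^c\Delta u,\qquad
0\leq\int\delta^{c}(u_*-u)\,dV\lesssim\int\delta^{c+2}\Delta u.
\end{equation}
By convexity, $U_t\leq U(z,t+1)-U(z,t)$, so
\begin{equation}\label{E:size}
|u_*|+U_t\lesssim Mu.
\end{equation}
Let $\Xi(Y)\geq0$ be the Levi form of $U(z,\er\tau)$ on the vector $(Y,2t')$. The chain rule and the
Cauchy--Schwarz inequality give
\begin{equation}\label{E:xi}
\levi u_*=\Xi-(n+1)U_t\,\levi\ell,\qquad|\dbar g_j(\overline Y)|^2\lesssim\mu\,\Xi(Y).
\end{equation}

\begin{proposition}\label{P:grad}
Let $a>0$ and $-1<b<a$. Suppose that $\int|u|\delta^{a-1}dV$ and $\int\delta^{1+b}\Delta u$ are finite. If $c>(a+b)/2$,
there are $h_1,\dots,h_n\in\hol(\OM)$ with
\[
\int_\OM\Big|\frac{\bdy u_*}{\bdy z_j}-h_j\Big|\,\delta^c\,dV<\infty.
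\]
\end{proposition}
\begin{proof}
Put $\gamma=c-(a+b)/2$. By Theorem~\ref{T:maj} and \eqref{E:size}, there is a smooth log-psh $s\geq1$ with
\[
|u_*|+(n+1)U_t\leq s,\qquad\int s\,\delta^{a+\gamma-1}dV<\infty.
\]
By the sub-mean-value inequality, $\lambda=\log s$ satisfies $0\leq\lambda\leq K\ell$ for some $K$. Put
\[
v=u_*/s,\qquad q=v-\gamma\ell,\qquad p=\gamma\lambda/K-\gamma\ell.
\]
Then $|v|\leq1$, $e^q$ is comparable to $\delta^\gamma$, and $\delta^\gamma\leq e^p\leq1$. Differentiating $u_*=e^\lambda v$ and using
\eqref{E:xi}, we get
\[
\levi v\geq\Xi/s-\levi\ell-\levi\lambda-|\lambda'|^2-2\er(v'\overline{\lambda'}).
\]
Now $2\er(v'\overline{\lambda'})\leq|q'|^2+2|\lambda'|^2+\gamma^2|\ell'|^2$, and $|\ell'|^2\lesssim\levi\ell$ by \eqref{E:df}.
Therefore, for some $c_0>0$,
\begin{align*}
\levi e^q&\geq e^q\big(\Xi/s-C\levi\ell-\levi\lambda-3|\lambda'|^2\big),\\
\levi e^p&\geq c_0\,\delta^\gamma|\lambda'|^2-C\levi\ell.
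\end{align*}
Choose $c_1>0$ small, and then $c_2>0$ much smaller. The function
\[
\Phi=\lambda+(1+b+\gamma)\ell+c_1e^p+c_2e^q
\]
is strictly psh and satisfies $\levi\Phi\gtrsim\delta^\gamma\,\Xi/s$. Also, $e^{-\Phi}$ is comparable to
$\delta^{1+b+\gamma}/s$. By \eqref{E:xi}, $|\dbar g_j|^2_{\ddb\Phi}\lesssim\mu s\delta^{-\gamma}$. H\"ormander's theorem
and \eqref{E:fub} now give $h_j\in\hol(\OM)$ with
\[
\int|g_j-h_j|^2\,\frac{\delta^{1+b+\gamma}}{s}\,dV\lesssim\int\mu\,\delta^{1+b}dV<\infty.
\]
By the Cauchy--Schwarz inequality, $\int|g_j-h_j|\delta^cdV<\infty$. Finally,
$|\bdy u_*/\bdy z_j-g_j|\lesssim U_t/\delta\lesssim\delta\mu$. This is integrable against $\delta^c$, because $c>b$.
\end{proof}

\begin{proof}[{\bf The proof of Theorem~\ref{T:pot}}]
Write $L^1_a=L^1(\delta^{a-1}dV)$. By \eqref{E:fub}, $u_*-u\in L^1_a$ for every $a\geq b$.
\smallskip

\noindent{\bf Step I.} {\em There are $a>b$ and $H\in\hol(\OM)$ with $u-\er H\in L^1_a$.}

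By \eqref{E:xi} and the bounds preceding it, $\ddb u_*=O(\delta^{-A})$ for some $A$. Put $\alpha=i\dbar u_*-i\bdy u_*$, so that
$d\alpha=2\ddb u_*$. Let $\pi_x$, $0\leq x\leq1$, be the flow of a smooth inward-pointing vector field $Z$ along which $\delta$ does not
decrease. Then $\pi_1(\OM)\Subset\OM$. The homotopy formula gives a smooth real function $F$ with
\[
\alpha+dF=\pi_1^*\alpha-\int_0^1\pi_x^*(Z\lrcorner\,d\alpha)\,dx=O(\delta^{-A}).
\]
The $(0,1)$-part of the left-hand side is $\dbar(F+iu_*)$. By Lemma~\ref{L:l2}, there is an $H\in\hol(\OM)$ with
$F+iu_*-iH\in L^2(\delta^{2A}dV)$. Take imaginary parts.
\smallskip

\noindent{\bf Step II.} {\em If $u\in L^1_a$, $a>b$, and $a'>(a+b)/2$, then $u-\er H\in L^1_{a'}$ for some $H\in\hol(\OM)$.}

Fix $c\in((a+b)/2,a')$, and let $h_j$ be as in Proposition~\ref{P:grad}. Near a boundary point, make a unitary change of
coordinates so that $\er z_n$ is the outer normal direction, and transform $(h_j)$ as a covector. In a suitable small box about this point, the slices
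of $\OM$ in the $z_n$-direction are simply connected and meet a fixed hyperplane $\{z_n=\mathrm{const}\}$. So
$h_n=\frac12\bdy H/\bdy z_n$ for a function $H$ holomorphic in the part of $\OM$ inside the box. The derivative of
$u_*-\er H$ in the direction $\er z_n$ then lies in $L^1(\delta^cdV)$. Since $c>0$, Hardy's inequality gives
$u_*-\er H\in L^1_c$ in a smaller box.

We obtain a finite open cover $\{V_k\}$ of $\overline\OM$, and functions $H_k\in\hol(\OM\cap V_k)$ with
$u-\er H_k\in L^1_c$ on $\OM\cap V_k$. (On one set $V_0\Subset\OM$ we take $H_0=0$.) On overlaps, $\er(H_k-H_l)\in L^1_c$.
Interior estimates for harmonic functions give $\nabla(H_k-H_l)\in L^1(\delta^cdV)$, and then Hardy's inequality gives
$H_k-H_l\in L^1_c$. Both conclusions hold on $\OM\cap V$, for any $V\Subset V_k\cap V_l$.

Let $\{\chi_k\}$ be a partition of unity subordinate to the cover, and put
\[
f=\dbar\sum_k\chi_kH_k=\sum_{k,l}\chi_l\,(H_k-H_l)\,\dbar\chi_k.
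\]
Apply Theorem~\ref{T:maj} to the psh functions $|H_k-H_l|$, and add the results. This gives a log-psh $s\in L^1_{a'}$ with $|f|\leq s$.
By Lemma~\ref{L:l2}, with $\Phi=\log s$ and $r=1-a'$, there is a solution of $\dbar x=f$ with
\[
\int|x|^2s^{-1}\delta^{a'-1}dV\lesssim\int s\,\delta^{a'-1}dV<\infty.
\]
By the Cauchy--Schwarz inequality, $x\in L^1_{a'}$. The function $H=\sum\chi_kH_k-x$ is holomorphic, and
$u-\er H=\sum\chi_k(u-\er H_k)+\er x$ lies in $L^1_{a'}$.
\smallskip

\noindent{\bf Step III.} {\em Conclusion.}

Subtracting $\er H$ does not change $\Delta u$. So Step~I, followed by finitely many applications of Step~II, proves Part~(1).

For Part~(2) we may assume that $\eps<1$ and, by Part~(1), that $u\in L^1_{\eps/2}$. Apply Proposition~\ref{P:grad} with
$a=\eps/2$, $b=-\eps$ and $c=0$. Put $H(z)=2\int_0^1\sum z_jh_j(xz)\,dx$. The radial derivative of $u_*-\er H$ is
$2\er\sum z_j(\bdy u_*/\bdy z_j-h_j)$, which lies in $L^1(dV)$. Hence the integrals of $|u_*-\er H|$ over the dilates of $\bdy\OM$ are
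bounded. Since $u\leq u_*$, we are done.
\end{proof}

\section{Proofs of the Main Theorems}\label{S:main}

\begin{proof}[{\bf The proof of Main Theorem~\ref{MT:pos}}]
Let $X$ be the divisor of $f$. By the Poincar\'e--Lelong formula, $\Delta\log|f|$ is a constant multiple of $\sigma_X$. Apply
Theorem~\ref{T:pot} to $u=\log|f|$. The function $fe^{-H}$ has divisor $X$ and the required growth.
\end{proof}

The counterexamples rest on Lindel\"of's phenomenon for entire functions of integer order \cite{Li}. The function
\[
\mathcal G(x)=\prod_{j\geq1}(1-x/j)e^{x/j}
\]
is not of exponential type, although $\mathcal G(x)\mathcal G(-x)=\sin(\pi x)/(\pi x)$ is. Logarithmic effects
on related domains were found by Herbort \cite{Her} for the Bergman kernel, and by Berndtsson \cite{Be} for sup-norm estimates.

In the next lemma $\OM$ is a strictly star-shaped complete Reinhardt domain, and $d\sigma$ is any smooth positive torus-invariant measure on
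$\bdy\OM$.

\begin{lemma}\label{L:crit}
Let $\alpha_k\in\mathbb N^n$ be pairwise linearly independent, and put $M_k=\int_{\bdy\OM}|\zeta^{\alpha_k}|\,d\sigma$. Suppose that,
for all large $k$, there are torus-invariant sets $S_k^1,S_k^2\subset\bdy\OM$ such that
\begin{itemize}
\item[a)] $\int_{S^i_k}|\zeta^{\alpha_k}|\,d\sigma\gtrsim M_k$ for $i=1,2$;
\item[b)] $|\zeta^{\alpha_k}|\geq k^2M_k$ on $S^1_k$, and
$\inf_{S_k^2}|\zeta^{\alpha_k}|\geq e^{k^3}\sup_{S_k^1}|\zeta^{\alpha_k}|$.
\end{itemize}
Then the conclusion of Main Theorem~\ref{MT:neg} holds on $\OM$ for every $a\geq0$.
\end{lemma}
\begin{proof}
For a function $F$, put $I(F,\varrho)=\int_{\bdy\OM}|F(\varrho\zeta)|\,d\sigma$. Let $\|F\|_0=\sup_{\varrho<1}I(F,\varrho)$, and for $a>0$
let $\|F\|_a=\int_0^1(1-\varrho)^{a-1}I(F,\varrho)\,d\varrho$. Then $g\in N_a$ if and only if $\|\log^+|g|\|_a<\infty$. If moreover $g(0)\neq0$,
the sub-mean-value inequality on circles gives $\|\log|g|\|_a<\infty$.

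Let $d_k=|\alpha_k|$, and put
\[
H_k=\frac{d_k^a}{k^2M_k}\,z^{\alpha_k},\qquad f_\pm=\prod_k\mathcal G(\pm H_k).
\]
Since $\|H_k\|_a\lesssim k^{-2}$, the series $\sum|H_k|$, and hence both products, converge locally uniformly. Moreover
$\log|f_+f_-|\leq\pi\sum|H_k|$, so $f_+f_-\in N_a$.

Suppose that $g\in N_a$ has the same divisor as $f_+$. As $\OM$ is contractible, $g=f_+e^h$ with $h\in\hol(\OM)$. Expanding each factor of
$\mathcal G$, we find that for $x\geq0$
\[
\frac1{2\pi}\int_0^{2\pi}\log|\mathcal G(xe^{i\theta})|\,e^{-i\theta}d\theta
=\frac12\sum_{j<x}\Big(\frac xj-\frac jx\Big)=\frac x2\log^+x+O(x).
\]
Consider the Fourier coefficient of index $\alpha_k$ of $\log|g|$, on a torus in $\OM$ centred at $0$. For $l\neq k$, the function
$\log|\mathcal G(H_l)|$ contributes nothing, since its frequencies are multiples of $\alpha_l$. The function $\er h$ contributes $t_k|H_k|$, where the constant
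$t_k\in\C$ does not depend on the torus. Therefore
\[
I(\log|g|,\varrho)\geq\int_{\bdy\OM}|H_k(\varrho\zeta)|\,
\Big|\tfrac12\log^+|H_k(\varrho\zeta)|+t_k+O(1)\Big|\,d\sigma.
\]
Let $k$ be large and $1-1/d_k\leq\varrho<1$. By (b), $|H_k(\varrho\zeta)|\geq1/4$ on both sets $S_k^i$, and the values of its logarithm on the two
sets differ by at least $k^3$. So the last factor in the integrand is at least $k^3/4-C$ on one of the two sets. By (a),
$I(\log|g|,\varrho)\gtrsim k\,d_k^a$. Hence $\|\log|g|\|_a\gtrsim k$ for all large $k$, which is a contradiction.
\end{proof}

\begin{proof}[{\bf The proof of Main Theorem~\ref{MT:neg}}]
{\bf Case (i)} {\em The domain $\OM_1$.}

Write $\OM_1=\{|w|^2+\phi(z)<1\}$. This defining function is a psh polynomial with positive radial derivative on the boundary. We may take
$d\sigma=dV(z)\,d(\arg w)$. Let $N=N_k=\lceil e^{32k^3}\rceil$ and $\zeta^{\alpha_k}=z_1^2w^N$.

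On the boundary, $|w|^N\leq e^{-N\phi/2}$. Integrating first in $z_2,\dots,z_{n-1}$, and writing $x=|z_1|$, we get
\[
M_k\lesssim N^{3-n}\int_0^\infty x^3e^{-Nx^8/2}\min\big(N^{-1}x^{-4},N^{-1/4}\big)\,dx\lesssim N^{2-n}\log N.
\]
Let $S_k^1$ and $S_k^2$ be the parts of the boundary where $|z_2|\leq N^{-1/2}x^{-2}$, where $|z_j|\leq N^{-1/2}$ for $3\leq j<n$, and where,
respectively,
\[
N^{-12/64}\leq x\leq N^{-11/64}\qquad\text{and}\qquad N^{-9/64}\leq x\leq N^{-8/64}.
\]
On these sets $\phi\leq n/N$, so $|\zeta^{\alpha_k}|$ is comparable to $x^2$. Its integral over either set is comparable to
$N^{2-n}\int dx/x$, that is, to $N^{2-n}\log N$. This gives (a). On $S_k^1$ we have $|\zeta^{\alpha_k}|\gtrsim N^{-3/8}$, and
$\inf_{S_k^2}|\zeta^{\alpha_k}|\gtrsim N^{1/16}\sup_{S_k^1}|\zeta^{\alpha_k}|$. This gives (b) for large $k$.
\smallskip

\noindent{\bf Case (ii)} {\em The domain $\OM_2$.}

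Let $\xi$ be a smooth convex function on $\mathbb R$, with $\xi(t)=0$ for $t\leq-1$ and $\xi(t)=t$ for $t\geq1$. Put $L_k=8^k$,
$t=\log|z|$, and
\[
\phi(z)=\sum_{k\geq1}\Big(\frac3{N_k}-\frac3{N_{k+1}}\Big)\,\xi(t+L_k).
\]
Here the positive integers $N_k$ satisfy $N_{k+1}\geq3N_k$, and grow so fast that the series converges in $C^\infty(\C)$. Then $\phi$ is smooth, radial and
subharmonic. Let $\vartheta$ be smooth and convex on $[0,\infty)$, zero on $[0,1]$ and positive on $(1,\infty)$. Define
\[
\OM_2=\{(z,w)\in\C^2:\ |w|^2e^{2\phi(z)}+\vartheta(|z|)<1\}.
\]
This defining function is smooth and psh, with positive radial derivative on the boundary. We may take $d\sigma=dV(z)\,d(\arg w)$.

Let $\zeta^{\alpha_k}=zw^{N_k}$. In the variable $t$, the measure $|\zeta^{\alpha_k}|\,d\sigma$ has density at most $4\pi^2e^{3t-N_k\phi}$,
with equality for $t\leq0$. The exponent $3t-N_k\phi$ is concave in $t$, and is constant on $[-L_k+1,-L_{k-1}-1]$. Its slope is at least $2$ for $t\leq-L_k-1$,
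and at most $-6$ for $t\geq-L_{k-1}+1$. Let $D_k$ be the value of $e^{3t-N_k\phi}$ on that interval. Then $M_k$ is comparable to $D_kL_k$, and
$|\zeta^{\alpha_k}|=D_ke^{-2t}$ on the interval. The sets
\[
S_k^1=\{-L_k/3<t<-L_k/4\},\qquad S_k^2=\{-3L_k/4<t<-2L_k/3\}
\]
therefore satisfy (a) and (b) for large $k$. In both cases, Lemma~\ref{L:crit} completes the proof.
\end{proof}

\end{document}
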